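\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim}{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\w}{\omega}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\rest}{\!\restriction\!}
\newcommand{\forces}{\Vdash}
\newcommand{\set}[2]{\{#1 : #2\}}
\newcommand{\seq}[2]{\langle #1 : #2\rangle}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\continuum}{\mathfrak{c}}
\newcommand{\dom}{\mathfrak{d}}
\newcommand{\bdd}{\mathfrak{b}}
\newcommand{\CP}{\mathsf{CP}}
\newcommand{\MH}{\mathsf{MH}}

\begin{document}

\title{Roitman's $\Delta$ and the two box product problems}
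\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The box product problem has two standard forms, which ask about the normality of $\square\R^\w$ and of $\square(\w+1)^\w$. We show that they are not equivalent. Every model of $\mathsf{ZFC}$ has a ccc extension in which
(1) Roitman's principle $\Delta$ holds, and both $\square(\w+1)^\w$ and $\square\Q^\w$ are paracompact;
(2) $\square(2^\w)^\w$ and $\square\R^\w$ are not normal;
(3) more generally, the countable box power of an analytic set is normal exactly when the set is countable;
(4) there are no pathways.
Over a model of $\mathsf{GCH}$ the extension has $\continuum=\aleph_3$, the least possible value.
\end{abstract}

\maketitle

\section{Introduction}

Is the box product $\square\R^\w$ normal? This question goes back to Tietze, and is known as the \emph{box product problem}; its history is told in \cite{Roitman2} and \cite{RW}. Rudin \cite{Rudin} proved that the answer is yes under the Continuum Hypothesis. There are $\mathsf{ZFC}$ counterexamples to nearby statements: one loses normality by allowing the irrationals as a factor (van Douwen \cite{vD1}), or by allowing uncountably many factors (Lawrence \cite{Lawrence2}).

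Much of the work on the problem concerns the closed subspace $\square(\w+1)^\w$, which serves as a test case. The classical hypotheses do not tell the test case apart from the general one. Each of $\bdd=\dom$ (van Douwen \cite{vD2}), $\dom=\continuum$ (Roitman \cite{Roitman1}) and the Model Hypothesis $\MH$ (Roitman \cite{Roitman2}) makes \emph{every} countable box product of compact metrizable spaces paracompact. The proofs go through the \emph{nabla product} $\nabla_nX_n$, in which two points of $\square_nX_n$ are identified if they differ in finitely many coordinates. For compact factors, Kunen \cite{Kunen} showed that one of these two products is paracompact if and only if the other is.

Roitman \cite{Roitman2} isolated a principle $\Delta$ that is tailored to $\w+1$. Barriga-Acosta and Gartside \cite{BAG} proved that $\Delta$ is equivalent to the monotone normality of $\nabla(\w+1)^\w$, and that it makes $\square(\w+1)^\w$ paracompact. Barriga-Acosta, Brian and Dow \cite{BBD} then placed the existence of pathways, in the sense of P.~E.~Cohen \cite{Cohen}, between $\MH$ and $\Delta$, and found pathways in many ccc extensions. (For later work on pathways, see \cite{DG}.) They record the implications
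$$
\begin{array}{ccccc}
 & & \square\R^\w\text{ paracompact} & \Longrightarrow & \square\R^\w\text{ normal}\\[1mm]
 & & \Downarrow & & \Downarrow\\[1mm]
\Delta & \Longrightarrow & \square(\w+1)^\w\text{ paracompact} & \Longrightarrow & \square(\w+1)^\w\text{ normal}
\end{array}
$$
and leave open whether the vertical arrows reverse, and whether any of these statements can fail. We show that the whole bottom row can hold while the whole top row fails.

\begin{theorem}\label{thm:main}
There is a ccc poset of size $2^{\aleph_2}$ that forces the following.
\begin{enumerate}
\item $\Delta$ holds, and every box product of countably many countable metrizable spaces is paracompact.
\item Neither $\square(2^\w)^\w$ nor $\nabla(2^\w)^\w$ is normal.
\end{enumerate}
\end{theorem}

Here are three consequences.
\begin{itemize}
\item[(a)] The normality of $\square\R^\w$ is independent of $\mathsf{ZFC}+\Delta$. So Tietze's question consistently has a negative answer, and it cannot be reduced to the question about $\square(\w+1)^\w$.
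\item[(b)] It is consistent that $\square\Q^\w$ is paracompact while $\square\R^\w$ is not normal. In the same model, a countable box product of nonempty compact metrizable spaces is normal if and only if all but finitely many factors are countable.
\item[(c)] A ccc extension of a model of $\mathsf{GCH}$, with $\dom=\aleph_2$ and $\continuum=\aleph_3$, need not contain a pathway. This rules out the general construction of pathways contemplated at the end of \cite{BBD}.
\end{itemize}
We do not decide here whether $\Delta$ itself is a theorem of $\mathsf{ZFC}$.

In Section~\ref{sec:CP} we derive part (1) of the theorem from a new combinatorial principle $\CP$. In Section~\ref{sec:matrices} we describe, in $\mathsf{ZFC}$, a non-normal topology on the set of $\w_1\times\w_2$ matrices of zeros and ones. The poset is built in Section~\ref{sec:forcing}. In Section~\ref{sec:failure} we show that it turns the ground model space of matrices into a closed subspace of $\nabla(2^\w)^\w$, and in Section~\ref{sec:finding} that it forces $\CP$. The two halves are compatible because $\CP$ compares one real at a time with a fixed dominating family, whereas the failure of normality comes from the way pairs of reals are related.

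\section{$\CP$ and $\Delta$}\label{sec:CP}

We begin with two definitions, in the form used in \cite{BBD}. Let $\partial\w^\w$ be the set of partial functions from $\w$ to $\w$ whose domain is infinite and co-infinite. For a partial function $z$, write $z\not>^*h$ if $z(n)\leq h(n)$ for infinitely many $n\in\mathrm{dom}(z)$.
\begin{itemize}
\item[$\Delta$:] One can assign $H_x\in\w^\w$ to each $x\in\partial\w^\w$ so that, whenever $x\setminus y$ and $y\setminus x$ are infinite and $x,y$ agree at almost all points of their common domain, either $x\setminus y\not>^*H_y$ or $y\setminus x\not>^*H_x$.
\end{itemize}
A \emph{pathway} is an increasing sequence $\seq{A_\a}{\a<\kappa}$ with union $\w^\w$ such that each $A_\a$ is closed under joins and Turing reducibility, and does not dominate $A_{\a+1}$.

Our \emph{catching principle} asks only that a dominating family be filtered, rather than all of $\w^\w$.
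\begin{itemize}
\item[$\CP$:] There are an increasing sequence $\seq{F_\a}{\a<\kappa}$ of subsets of $\w^\w$ whose union is dominating, and functions $u_\a\in\w^\w$ for $\a<\kappa$, with the following property. For each $x\in\w^\w$ there is $\a_0<\kappa$ such that, whenever $\a_0\leq\a<\kappa$, $f\in F_\a$ and $x\not\leq^*f$, we have
$$f(n)<x(n)\leq u_\a(n)\quad\text{for infinitely many }n.$$
\end{itemize}
Given a witness to $\CP$, we may choose for each $x\in\w^\w$ an ordinal $\a(x)$ that works as $\a_0$, and is so large that $x\leq^*f_x$ for some $f_x\in F_{\a(x)}$. We make these choices depend only on the $=^*$-class of $x$.

Both $\bdd=\dom$ and the existence of a pathway imply $\CP$. Given a scale $\seq{f_\a}{\a<\dom}$, take $F_\a=\set{f_\b}{\b<\a}$ and $u_\a=f_\a$. Given a pathway, take $F_\a=A_\a$, and let $u_\a$ be nondecreasing and not dominated by any member of $A_\a$. If $x\in A_\a$, and $S\sub\w$ is infinite with characteristic function in $A_\a$, then $n\mapsto x(\min(S\setminus n))$ belongs to $A_\a$. Since $u_\a$ is nondecreasing and exceeds this function infinitely often,
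\begin{equation}\label{eq:path}
x(n)\leq u_\a(n)\quad\text{for infinitely many }n\in S.
\end{equation}
Now apply this to $S=\set{n}{f(n)<x(n)}$.

\begin{theorem}\label{thm:Delta}
$\CP$ implies $\Delta$.
\end{theorem}
\begin{proof}
For $x\in\partial\w^\w$, let $\tilde x\in\w^\w$ extend $x$ by zeros, and put $H_x=\max(f_{\tilde x},u_{\a(\tilde x)})$. Suppose $x\setminus y$ and $y\setminus x$ are infinite, and say $\a(\tilde x)\leq\a(\tilde y)$. If $\tilde x\leq^*f_{\tilde y}$, then clearly $x\setminus y\not>^*H_y$. If not, there are infinitely many $n$ with
$$\tilde y(n)\leq f_{\tilde y}(n)<\tilde x(n)\leq H_y(n).$$
Each of them lies in $\mathrm{dom}(x\setminus y)$, so again $x\setminus y\not>^*H_y$.
\end{proof}

Lawrence \cite{Lawrence1} proved that $\square\Q^\w$ is paracompact if $\bdd=\dom$ or $\dom=\continuum$. As $\dom=\continuum$ yields a pathway \cite{BBD}, the next theorem extends his result.

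\begin{theorem}\label{thm:countable}
Assume $\CP$, and let $K_n$ be a countable metrizable space for each $n$. Then every open cover of $X=\square_nK_n$ has a refinement by pairwise disjoint open sets. In particular, $X$ is paracompact.
\end{theorem}
\begin{proof}
Assume that the underlying set of each $K_n$ is a subset of $\w$, so that $X\sub\w^\w$. Since $K_n$ embeds in the Cantor set, it has a compatible ultrametric. Balls are then clopen, and if two balls meet, one of them contains the center of the other.

Fix an open cover. For each $x\in X$ choose balls $O_x(n)$ centered at $x(n)$ such that $\prod_nO_x(n)$ lies in a member of the cover, and
\begin{equation}\label{eq:small}
j\in O_x(n)\setminus\{x(n)\}\ \Longrightarrow\ j>\max\{f_x(n),u_{\a(x)}(n),x(0),\dots,x(n)\}.
\end{equation}
Let $S(x,n)$ be the set of $x'\in X$ that agree with $x$ on $[n,\w)$ and satisfy $x'(i)\leq\max_{l<n}x(l)$ for all $i<n$. This finite set contains $x$. Put
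$$V_x(n)=\textstyle\bigcap_{x'\in S(x,n)}O_{x'}(n)\qquad\text{and}\qquad V_x=\prod_nV_x(n).$$
Then $V_x(n)$ is a ball centered at $x(n)$. If $x'\in S(x,n)$, then $S(x',n)\sub S(x,n)$, and so $V_x(n)\sub V_{x'}(n)$.

\begin{claim}
Suppose $V_x\cap V_y\neq\emptyset$ and $\a(x)\leq\a(y)$. Then $y\in V_{x'}$ for some $x'=^*x$. If $\a(x)=\a(y)$, then $x=^*y$.
\end{claim}

\noindent\emph{Proof of Claim.}
For each $n$, either $x(n)\in V_y(n)$ or $y(n)\in V_x(n)$. By \eqref{eq:small}, both fail when $y(n)<x(n)\leq u_{\a(y)}(n)$. If $x\not\leq^*f_y$, then $\CP$ would supply such an $n$. Hence $x\leq^*f_y$. By \eqref{eq:small} again, for almost all $n$ we can have $x(n)\in V_y(n)$ only if $x(n)=y(n)$. Therefore $y(n)\in V_x(n)$ for almost all $n$. If $\a(x)=\a(y)$, then also $y\leq^*f_x$ by symmetry, and \eqref{eq:small} gives $x=^*y$.

If $y\in V_x$ we are done. Otherwise let $n$ be largest with $y(n)\notin V_x(n)$. Then $x(n)\in V_y(n)\setminus\{y(n)\}$, so $x(n)>y(i)$ for all $i\leq n$. Let $x'$ agree with $y$ on $[0,n]$ and with $x$ elsewhere. For $m>n$ we have $x'\in S(x,m)$, and thus $y(m)\in V_x(m)\sub V_{x'}(m)$. So $y\in V_{x'}$. \hfill{\scriptsize$\square$}

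\vspace{2mm}
Let $U_\a=\bigcup\set{V_x}{\a(x)<\a}$. If $y\notin U_\a$, then $\a(y)\geq\a$, and the claim shows that $V_y$ misses $U_\a$. So $U_\a$ is clopen. Each $=^*$-class in $X$ is countable. List it as $x_0,x_1,\dots$, and form the open sets
$$V_{x_j}\setminus\big(U_{\a(x_j)}\cup V_{x_0}\cup\dots\cup V_{x_{j-1}}\big).$$
Taken over all classes, these sets refine the given cover. They are pairwise disjoint: for distinct classes with the same ordinal this follows from the claim, and in the other cases from the definition. They cover $X$, as one sees by choosing, for a given $y$, a set $V_{x_j}\ni y$ with first $\a(x_j)$ and then $j$ as small as possible.
\end{proof}

Pathways, unlike $\CP$, also handle the Cantor set. For $x,y\in(2^\w)^\w$ and $f\in\w^\w$, write
$$x\sim_fy\quad\text{if}\quad x(n)\rest f(n)=y(n)\rest f(n)\text{ for almost all }n.$$
This is an equivalence relation whose classes are open in $\square(2^\w)^\w$. We need the following standard fact (compare \cite{Kunen}). It shows in particular that the $\sim_f$-classes give a base for $\nabla(2^\w)^\w$.

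\begin{lemma}\label{lem:tube}
If $U$ is open in $\square(2^\w)^\w$ and contains the $=^*$-class of $x$, then $U$ contains the $\sim_f$-class of $x$ for some $f$.
\end{lemma}
\begin{proof}
For each $k$, the points agreeing with $x$ on $[k,\w)$ form a compact subset of $U$. So there is $f_k$ such that $y\in U$ whenever $y(n)\rest f_k(n)=x(n)\rest f_k(n)$ for all $n\geq k$. Take $f(n)=\max_{k\leq n}f_k(n)$.
\end{proof}

The next proof follows the familiar pattern of Roitman's arguments from $\MH$.

\begin{lemma}\label{lem:pathnormal}
If there is a pathway, then $\nabla(2^\w)^\w$ is normal.
\end{lemma}
\begin{proof}
Take two disjoint closed sets, and a representative $x$ for each of their points. Choose $\ell_x\in\w^\w$ such that the $\sim_{\ell_x}$-class of $x$ misses the other set, and choose $\b(x)$ such that $A_{\b(x)}$ contains $\ell_x$ and a code for $x$. Let $H_x=\max(\ell_x,u_{\b(x)})$, with $u_\a$ as in \eqref{eq:path}. Suppose $x$ and $y$ come from different sets and $\b(x)\leq\b(y)$. The set $S=\set{n}{x(n)\rest\ell_x(n)\neq y(n)\rest\ell_x(n)}$ is infinite and coded in $A_{\b(y)}$. By \eqref{eq:path}, $\ell_x(n)\leq\min(H_x(n),H_y(n))$ for infinitely many $n\in S$. So the $\sim_{H_x}$-class of $x$ misses the $\sim_{H_y}$-class of $y$.
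\end{proof}

\section{A non-normal space of matrices}\label{sec:matrices}

Let $D=\w_1\times\w_2$, ordered coordinatewise. This poset is well-founded, every countable subset has a strict upper bound, and every antichain is finite. We regard $g\in2^D$ as a matrix, with rows $g(\xi,\cdot)$ and columns $g(\cdot,\a)$. For $e=(\xi,\a)\in D$, let
$$R_e=\set{\g\in D}{\g\not\geq e}=(\xi\times\w_2)\cup(\w_1\times\a),$$
and write $g\approx_eg'$ if $g$ and $g'$ agree on $R_e$. These equivalence relations become finer as $e$ increases. Let $Y$ be the space $2^D$ with the $\approx_e$-classes, $e\in D$, as a base. Define
\begin{align*}
Z_0&=\set{g\in Y}{\text{every column of $g$ is eventually }0},\\
Z_1&=\set{g\in Y}{\text{every row of $g$ is eventually }1}.
\end{align*}
These sets are closed, since any one row or column lies in some $R_e$. They are disjoint, since a matrix whose $\aleph_1$ rows are all eventually $1$ has a column consisting entirely of $1$'s. They cannot be separated:

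\begin{theorem}\label{thm:matrices}
For every map $\e:Z_0\cup Z_1\to D$ there are $g_0\in Z_0$, $g_1\in Z_1$ and $g\in Y$ such that $g\approx_{\e(g_0)}g_0$ and $g\approx_{\e(g_1)}g_1$.
\end{theorem}
\begin{proof}
It suffices to find $g_0\in Z_0$ and $g_1\in Z_1$ that agree on $R_{\e(g_0)}\cap R_{\e(g_1)}$. Call a function $t:R_{(\xi,\a)}\to2$ a \emph{$(\xi,\a)$-fragment} if its rows of index $<\xi$ are eventually $1$ and its columns of index $<\a$ are eventually $0$.

\begin{claim}
There is a $(\xi,\a)$-fragment $t$, for some $(\xi,\a)\in D$, such that every $(\xi,\a')$-fragment containing $t$ extends to some $g\in Z_1$ with $\e(g)\in\{\xi\}\times\w_2$.
\end{claim}

\noindent\emph{Proof of Claim.}
Suppose not. We build an increasing sequence of $(\xi,\a_\xi)$-fragments $t_\xi$ for $\xi<\w_1$, starting with the empty $(0,0)$-fragment and taking unions at limits. Given $t_\xi$, choose a $(\xi,\a_{\xi+1})$-fragment $t'\supseteq t_\xi$ having no extension $g\in Z_1$ with $\e(g)\in\{\xi\}\times\w_2$. Obtain $t_{\xi+1}$ from $t'$ by filling the rest of row $\xi$ with $1$'s. Then $g=\bigcup_{\xi<\w_1}t_\xi$ belongs to $Z_1$, and no $\xi$ can be the first coordinate of $\e(g)$. \hfill{\scriptsize$\square$}

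\vspace{2mm}
Fix $t$ and $\xi$ as in the claim, and a map $\zeta:\w_2\to[\xi,\w_1)$ taking each value unboundedly often. We build an increasing sequence of $(\xi,\a_\nu)$-fragments $s_\nu$ for $\nu<\w_2$, starting with $s_0=t$ and taking unions at limits. Given $s_\nu$, choose an extension $g^\nu\in Z_1$ and an ordinal $\a_{\nu+1}>\a_\nu$ with $\e(g^\nu)\leq(\xi,\a_{\nu+1})$. For $\a_\nu\leq\b<\a_{\nu+1}$, put
$$s_{\nu+1}(\eta,\b)=\begin{cases}g^\nu(\eta,\b)&\text{if }\eta<\zeta(\nu),\\0&\text{if }\eta\geq\zeta(\nu).\end{cases}$$
This is consistent with $s_\nu$ because $\zeta(\nu)\geq\xi$.

Now $g_0=\bigcup_{\nu<\w_2}s_\nu$ belongs to $Z_0$. Choose $\nu$ with $\e(g_0)\leq(\zeta(\nu),\a_\nu)$, and let $g_1=g^\nu$. Then
$$R_{\e(g_0)}\cap R_{\e(g_1)}\ \sub\ R_{(\zeta(\nu),\a_\nu)}\cap R_{(\xi,\a_{\nu+1})}\ =\ R_{(\xi,\a_\nu)}\cup(\zeta(\nu)\times\a_{\nu+1}),$$
and $g_0$ agrees with $g_1$ on the last set.
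\end{proof}

\section{Forcing with ties and promises}\label{sec:forcing}

We want to add a dominating family $\set{h_d}{d\in D}$, and a point $x_g\in(2^\w)^\w$ for each $g\in Y$, so that $g\approx_eg'$ implies $x_g\sim_{h_e}x_{g'}$. The part of the poset that adds the $h_d$ is modeled on Hechler's forcing \cite{Hechler} for adding a cofinal subset of $\w^\w$ of prescribed order type. The difficulty is that the two demands pull against each other. To extend $h_d$ we must decide names that depend on the $x_g$, while the $x_g$ are constrained by functions $h_e$ that lie above $d$. Lemma~\ref{lem:freeze} is what resolves this.

Let $\Lambda=2^D\times\w_1$, and call its members \emph{indices}. The second coordinate only supplies spare copies of each matrix. For $a=(g,\iota)\in\Lambda$ we write $g_a=g$ and $a(\g)=g(\g)$. We write $a\approx_eb$ if $g_a\approx_eg_b$, and $a\approx_\infty b$ if $g_a=g_b$. The letter $L$ always denotes a downward closed subset of $D$, and $L_d=\set{e\in D}{e<d}$.

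A \emph{tie} is a tuple $(a,b,e,k)$ with $a,b\in\Lambda$, $e\in D\cup\{\infty\}$, $k\in\w$ and $a\approx_eb$. Its \emph{level} is $e$. Preconditions and requests are defined together, by recursion on rank. A \emph{precondition} is a triple $p=(x^p,h^p,I^p)$ such that:
\begin{itemize}
\item[$\circ$] $x^p$ is a finite partial function from $\Lambda\times\w\times\w$ to $2$.
\item[$\circ$] $h^p=\seq{h^p_d}{d\in D}$, where the \emph{stems} $h^p_d$ belong to $\w^{<\w}$ and all but finitely many are empty.
\item[$\circ$] $I^p$ is a finite set of \emph{items}, each of which is a tie or a request.
\item[$\circ$] $p$ is \emph{coherent}, in the following sense. Let $\Gamma^p(n,m)$ be the graph on $\Lambda$ to which each tie $(a,b,e,k)\in I^p$ with $k\leq n$ contributes the edge $ab$, unless $e\in D$, $n<|h^p_e|$ and $h^p_e(n)\leq m$. If $a$ and $b$ are connected in $\Gamma^p(n,m)$, and $x^p(a,n,m)$ and $x^p(b,n,m)$ are both defined, then these two values are equal.
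\end{itemize}
We say that $p$ \emph{lives on} $L$ if $h^p_d$ is empty for $d\notin L$ and all items in $I^p$ have levels in $L\cup\{\infty\}$. A \emph{request} of \emph{level} $d\in D$ is a pair $(d,W)$, where $W$ is a countable set of triples $(n,m,w)$ with $n,m\in\w$ and $w$ a precondition living on $L_d$. These $w$ are the \emph{entries} of the request.

Lengthening stems or deleting ties can only remove edges, and so preserves coherence. An item \emph{occurs} in $p$ if it belongs to $I^p$ or occurs in an entry of a request in $I^p$. The \emph{support} of a precondition or an item is the set of all indices mentioned in it, at any depth. Supports are countable.

By recursion on the rank of $p$, define $q\leq p$ to mean that $x^q\supseteq x^p$, $I^q\supseteq I^p$, $h^q_d\supseteq h^p_d$ for all $d$, and
\begin{itemize}
\item[$(*)$] whenever $(d,W)\in I^p$ and $|h^p_d|\leq n<|h^q_d|$, there is $(n,m,w)\in W$ with $m\leq h^q_d(n)$ and $q\leq w$.
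\end{itemize}
This relation is reflexive, and it is transitive by induction on the rank of $p$. Write $q\leq_Lp$ if $q\leq p$, $h^q_d=h^p_d$ for all $d\notin L$, and all items in $I^q\setminus I^p$ have levels in $L\cup\{\infty\}$.

An \emph{$L$-map} is an injection $r$ from a countable subset of $\Lambda$ into $\Lambda$ such that $r(a)$ agrees with $a$ on $L$, and such that $a\approx_eb$ implies $r(a)\approx_er(b)$ for all $e\in D\cup\{\infty\}$. By renaming indices, $r$ acts on the items and preconditions whose supports lie in its domain. A composition of $L$-maps is an $L$-map, and an $L$-map is an $L'$-map when $L'\sub L$.

\begin{lemma}\label{lem:local}
Let $v,q,q'$ be preconditions, where $v$ lives on $L$. Let $r$ be an $L$-map defined on $\supp(v)$, with $q'\leq r(v)$. Suppose that
\begin{itemize}
\item[$\circ$] $x^q(a,n,m)=x^{q'}(r(a),n,m)$ whenever $a\in\supp(v)$ and the right side is defined,
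\item[$\circ$] $h^q_d=h^{q'}_d$ for all $d\in L$, and
\item[$\circ$] $i\in I^q$ whenever $i$ occurs in $v$ and $r(i)\in I^{q'}$.
\end{itemize}
Then $q\leq v$.
\end{lemma}
\begin{proof}
We use induction on the rank of $v$. The three inclusions are immediate. Suppose $(d,W)\in I^v$ and $|h^v_d|\leq n<|h^q_d|$. Then $d\in L$, so $h^q_d=h^{q'}_d$. As $q'\leq r(v)$, there is $(n,m,w)\in W$ with $m\leq h^q_d(n)$ and $q'\leq r(w)$. The hypotheses hold with $w$ in place of $v$, so $q\leq w$.
\end{proof}

We admit only those requests that can always be met without touching the stems outside $L_d$. They are called promises, and are defined by recursion on $d\in D$. Let $\PP_d$ be the set of preconditions $p$ such that every request in $I^p$ is a promise of level $<d$. (There is no restriction on the ties or stems of $p$.) A request $(d,W)$ is a \emph{promise} if its entries lie in $\PP_d$, and
\begin{itemize}
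\item[$(**)$] for all $n\in\w$, all $p\in\PP_d$ and all $L_d$-maps $\varphi$ defined on the support of $(d,W)$, there are $(n,m,w)\in W$ and $q\in\PP_d$ with $q\leq_{L_d}p$ and $q\leq\varphi(w)$.
\end{itemize}
By induction on $d$, and because $L_d$-maps compose, the image of a promise of level $d$ under an $L_d$-map is a promise.

Our poset $\PP$ consists of the preconditions $p$ such that every request in $I^p$ is a promise. It has size $2^{\aleph_2}$.

\begin{lemma}\label{lem:dense}
Let $p\in\PP$.
\begin{enumerate}
\item Any triple $(a,n,m)$ can be added to the domain of $x^p$, with no other change, to give an extension of $p$.
\item Adding a promise to $I^p$ gives an extension of $p$. So does adding a tie $(a,b,e,k)$, if $k$ is large enough.
\item For $d\in D$ and $j\in\w$ there is $q\leq p$ such that $h^q_d$ is $h^p_d$ followed by a single value $\geq j$, $h^q_e=h^p_e$ for all $e\not\leq d$, and all items in $I^q\setminus I^p$ have levels in $L_d\cup\{\infty\}$.
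\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use the value already taken on the component of $a$ in $\Gamma^p(n,m)$ if there is one, and either value otherwise. For (2), take $k$ above every $n$ that appears in the domain of $x^p$.

For (3), let $n=|h^p_d|$. Obtain $p^-\in\PP_d$ by deleting from $I^p$ the promises whose level is not in $L_d$. Apply $(**)$, with $\varphi$ the identity, to each promise $(d,W_i)\in I^p$ of level $d$ in turn. This gives $q^-\leq_{L_d}p^-$ and triples $(n,m_i,w_i)\in W_i$ with $q^-\leq w_i$. Form $q$ from $q^-$ by restoring the deleted promises, and appending to the stem at $d$ a value that is at least $j$ and every $m_i$. By Lemma~\ref{lem:local} with $r$ the identity, $q^-\leq w$ implies $q\leq w$ for all $w$ living on $L_d$. This gives $(*)$ for the promises of $p$ of level $\leq d$. At other levels the stems are unchanged.
\end{proof}

Write $p\cup p'$ for the triple obtained by taking the unions of the $x$-parts, of the stems at each level, and of the sets of items. Let $S_p$ be the finite set of indices mentioned in $x^p$ or in a tie of $I^p$. Let $E_p$ be the finite set of $d$ such that $h^p_d$ is nonempty or $I^p$ contains a promise of level $d$.

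\begin{lemma}\label{lem:fold}
Let $p,p'\in\PP$ have the same stems on $E_p\cap E_{p'}$. Suppose $\sigma:\Lambda\to\Lambda$ is the identity on $S_p$, carries the edges of each $\Gamma^{p'}(n,m)$ to edges of $\Gamma^p(n,m)$, and satisfies $x^p(\sigma(a),n,m)=x^{p'}(a,n,m)$ whenever the right side is defined. Then $p\cup p'$ is a common extension of $p$ and $p'$.
\end{lemma}
\begin{proof}
Let $q=p\cup p'$. The hypotheses on $\sigma$ show that $x^q$ is a function, and that $x^q(a,n,m)=x^p(\sigma(a),n,m)$ whenever the left side is defined. Every edge of $\Gamma^q(n,m)$ lies in $\Gamma^p(n,m)$ or in $\Gamma^{p'}(n,m)$, so $\sigma$ carries it to an edge of $\Gamma^p(n,m)$. Thus $q$ is coherent because $p$ is. Finally, $q$ has the same stems as $p$ on $E_p$, and the same stems as $p'$ on $E_{p'}$, so $(*)$ holds vacuously for both.
\end{proof}

\begin{corollary}
$\PP$ is ccc.
\end{corollary}
\begin{proof}
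Given uncountably many conditions, we may assume that the sets $S_p$ form a $\Delta$-system, that the sets $E_p$ do too, and that the stems agree on the root of the latter. The structure consisting of $S_p$, $x^p$ and all the graphs $\Gamma^p(n,m)$ is described by finitely many integers, once $S_p$ is enumerated. So there are only countably many isomorphism types over the root. Take distinct $p$ and $p'$ of the same type. Extend an isomorphism $S_{p'}\to S_p$ fixing the root by the identity, and apply Lemma~\ref{lem:fold}.
\end{proof}

Say that $L$ \emph{resolves} a countable set $s\sub\Lambda$ if, whenever $a,b\in s$ and $a(\g)\neq b(\g)$, there is $\g'\in L$ with $\g'\leq\g$ and $a(\g')\neq b(\g')$. The set on which two matrices differ has finitely many minimal elements. Hence $L_d$ resolves $s$ for all sufficiently large $d$.

The next lemma is the heart of the construction. If we refuse to lengthen the stems outside $L$, then a tie whose level is outside $L$ behaves like a tie of level $\infty$. We therefore make a copy of the condition in which such ties really do have level $\infty$, extend the copy, and pull the extension back.

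\begin{lemma}\label{lem:freeze}
Suppose $L$ resolves $s$, and $\W\sub\PP$ consists of conditions that live on $L$ and have supports contained in $s$. Let $p\in\PP$, and let $\varphi$ be an $L$-map with domain $s$. Assume that either
\begin{enumerate}
\item $\W$ is predense in $\PP$, or
\item $\varphi$ is the identity and $\W$ is predense below $p$.
\end{enumerate}
Then there are $w\in\W$ and $q\in\PP$ with $q\leq_Lp$ and $q\leq\varphi(w)$.
\end{lemma}
\begin{proof}
Call a tie $(a,b,e,k)\in I^p$ \emph{high} if $e\in D\setminus L$. For a high tie there are finitely many pairs $(n,m)$ with $k\leq n<|h^p_e|$ and $m<h^p_e(n)$. By Lemma~\ref{lem:dense}(1), we may assume that $x^p(a,n,m)$ and $x^p(b,n,m)$ are defined for all such pairs. By coherence they are equal.

\emph{The map $r$.} Let $t=\supp(p)\cup\varphi[s]$. For $c\in t$ define $c^*\in2^D$ as follows. If some $a\in s$ agrees with $c$ on $\set{\g'\in L}{\g'\leq\g}$, let $c^*(\g)=a(\g)$. This does not depend on $a$, because $L$ resolves $s$. If there is no such $a$, let $c^*(\g)=c(\g)$ for $\g\in L$, and $c^*(\g)=0$ for $\g\notin L$. Then $c^*$ agrees with $c$ on $L$, and $\varphi(a)^*=g_a$ for $a\in s$. Moreover,
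\begin{equation}\label{eq:star}
c^*(\g)\text{ depends only on the values of $c$ on }\set{\g'\in L}{\g'\leq\g}.
\end{equation}
Put $r(\varphi(a))=a$ for $a\in s$. For the other $c\in t$ put $r(c)=(c^*,\iota_c)$, where the $\iota_c<\w_1$ are distinct and are not second coordinates of members of $s\cup t$.

Each $R_e$ is downward closed, so \eqref{eq:star} shows that $r$ is an $L$-map. If $e\in D\setminus L$, then $L\sub R_e$, so \eqref{eq:star} also shows that $a\approx_eb$ implies $r(a)\approx_\infty r(b)$.

\emph{The copy $p'$.} Let $x^{p'}$ be $x^p$ with its indices renamed by $r$. Let $h^{p'}_d=h^p_d$ for $d\in L$, and let the other stems be empty. Let $I^{p'}$ consist of
\begin{itemize}
\item[$\circ$] the item $r(i)$, for each $i\in I^p$ with level in $L\cup\{\infty\}$, and
\item[$\circ$] the tie $(r(a),r(b),\infty,\max\{k,|h^p_e|\})$, for each high tie $(a,b,e,k)$.
\end{itemize}
The map $r^{-1}$ carries edges of $\Gamma^{p'}(n,m)$ to edges of $\Gamma^p(n,m)$, so $p'$ is coherent. Its requests are promises because $r$ is an $L$-map. Thus $p'\in\PP$.

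In case (2), $r$ is the identity on $t\cap r[t]=s$. Lemma~\ref{lem:fold}, with $\sigma=r^{-1}$ on $r[t]$ and $\sigma$ the identity elsewhere, then shows that $p$ and $p'$ are compatible. So in either case there are $w\in\W$ and $q'\in\PP$ with $q'\leq p'$ and $q'\leq w$.

\emph{The pullback $q$.} Let $J$ be the set of items with level in $L\cup\{\infty\}$ that occur in $p$ or in $\varphi(w)$. All requests in $J$ are promises. Define
\begin{align*}
x^q(c,n,m)&=x^{q'}(r(c),n,m)\quad\text{for $c\in t$, when the right side is defined},\\
h^q_d&=h^{q'}_d\ \text{ for }d\in L,\qquad h^q_d=h^p_d\ \text{ for }d\notin L,\\
I^q&=I^p\cup\set{i\in J}{r(i)\in I^{q'}}.
\end{align*}
As $r$ is injective, $x^q$ and $I^q$ are finite.

To check coherence, consider an edge of $\Gamma^q(n,m)$. Call it \emph{exceptional} if it comes from a high tie of level $e$ with $n<|h^p_e|$. By the first paragraph, $x^q$ is defined at both ends of an exceptional edge, with equal values. Every other edge is carried by $r$ to an edge of $\Gamma^{q'}(n,m)$. Given a path between two indices at which $x^q$ is defined, delete its exceptional edges. On each remaining piece, $x^q$ is defined at both ends, and the two values agree by the coherence of $q'$. So the values at the ends of the original path agree. Hence $q\in\PP$.

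Since $q'\leq w=r(\varphi(w))$, Lemma~\ref{lem:local} gives $q\leq\varphi(w)$. To see that $q\leq_Lp$, only $(*)$ needs checking. Suppose $(d,W)\in I^p$ and $|h^p_d|\leq n<|h^q_d|$. Then $d\in L$, so $r(d,W)\in I^{p'}$. As $q'\leq p'$, there is $(n,m,v)\in W$ with $m\leq h^q_d(n)$ and $q'\leq r(v)$. By Lemma~\ref{lem:local}, $q\leq v$.
\end{proof}

Let $G$ be $\PP$-generic over $V$. By Lemma~\ref{lem:dense}, $G$ determines functions $h_d=\bigcup_{p\in G}h^p_d\in\w^\w$, and points $x_a\in(2^\w)^\w$ with $x_a(n)(m)=x^p(a,n,m)$ for $p\in G$. Whenever $a\approx_eb$, some condition in $G$ contains a tie $(a,b,e,k)$. So coherence gives, for $e\in D$,
\begin{equation}\label{eq:ties}
a\approx_eb\ \Longrightarrow\ x_a\sim_{h_e}x_b,\qquad\text{and}\qquad a\approx_\infty b\ \Longrightarrow\ x_a=^*x_b.
\end{equation}

We take each name for a member of $\w^\w$ to be given by countable maximal antichains $\mathcal A_n$, where the members of $\mathcal A_n$ decide its $n^{\mathrm{th}}$ value. Names for members of $(2^\w)^\w$ are treated in the same way, with one antichain for each bit. The \emph{support} of a name is the union of the supports of the conditions in these antichains. We say that $L$ \emph{captures} the name if all these conditions live on $L$ and $L$ resolves its support. Every name is captured by $L_d$ for all sufficiently large $d$.

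\begin{theorem}\label{thm:dominate}
If $L_d$ captures a name $\dot f$ for a member of $\w^\w$, then $\forces\dot f\leq^*\dot h_d$.
\end{theorem}
\begin{proof}
Let $W=\set{(n,m,w)}{w\in\mathcal A_n\text{ and }w\forces\dot f(n)=m}$. By Lemma~\ref{lem:freeze}(1), applied to each $\mathcal A_n$, the request $(d,W)$ is a promise. The conditions $p$ containing it are dense. By $(*)$, each of them forces $\dot f(n)\leq\dot h_d(n)$ for all $n\geq|h^p_d|$.
\end{proof}

\section{The consistent failure of normality}\label{sec:failure}

In this section $Y$, $Z_0$, $Z_1$ and $\Lambda$ denote the sets computed in $V$. For $g\in Y$ write $x_g=x_{(g,0)}$. We first show that a point can be close to $x_a$ only when the ties account for it.

\begin{lemma}\label{lem:close}
Let $\dot z$ be a name for a member of $(2^\w)^\w$, with support $s$. If $a\in\Lambda$, $e\in D$, and some condition forces $\dot x_a\sim_{\dot h_e}\dot z$, then $a\approx_ec$ for some $c\in s$.
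\end{lemma}
\begin{proof}
Suppose there is no such $c$; in particular $a\notin s$. Fix $p$ and $n_0$ such that $p$ forces $\dot x_a(n)\rest\dot h_e(n)=\dot z(n)\rest\dot h_e(n)$ for all $n\geq n_0$. Fix $n\geq\max\{n_0,|h^p_e|\}$.

Let $t=\supp(p)\cup s\cup\{a\}$. Choose a permutation $\pi$ of $\Lambda$ that changes only second coordinates, fixes $s$ pointwise, and has $t\cap\pi[t]=s$. It induces an automorphism of $\PP$ that fixes $\dot z$ and $\dot h_e$ and sends $\dot x_a$ to $\dot x_{\pi(a)}$. By Lemma~\ref{lem:fold}, $p_0=p\cup\pi(p)$ extends both $p$ and $\pi(p)$. Thus
\begin{equation}\label{eq:twins}
p_0\ \forces\ \dot x_a(n)\rest\dot h_e(n)=\dot x_{\pi(a)}(n)\rest\dot h_e(n).
\end{equation}

Let $L=R_e$. There is $q\leq_Lp_0$ such that $|h^q_d|>n$ whenever $d\in L$ is the level of a tie in $I^q$. To find it, start from $p_0$, take the lexicographically largest $d$ for which this requirement fails, and apply Lemma~\ref{lem:dense}(3) until the stem at $d$ has length $>n$. The new ties have levels in $L_d\cup\{\infty\}$, so the largest failure, if any remains, is now smaller. After finitely many repetitions we reach $q$.

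Next delete from $I^q$ all items that do not occur in $p_0$. By Lemma~\ref{lem:local}, applied to the entries of the promises in $I^{p_0}$, we still have $q\leq_Lp_0$. Now every tie in $I^q$ has both of its indices in $t$ or both in $\pi[t]$.

Choose $m$ larger than all defined values $h^q_d(n)$, and such that $x^q$ is defined at no triple $(c,n,m)$. Each edge of $\Gamma^q(n,m)$ comes from a tie whose level is $\infty$ or $\geq e$, so it joins two $\approx_e$-equivalent indices. A path from $a$ to $\pi(a)$ would have to pass through $t\cap\pi[t]=s$, contrary to our assumption. So $a$ and $\pi(a)$ are not connected, and we may extend $x^q$ by giving $(a,n,m)$ the value $0$ and $(\pi(a),n,m)$ the value $1$. Since $e\notin L$, the stem at $e$ still has length $\leq n$. By Lemma~\ref{lem:dense}(3), a further extension forces $\dot h_e(n)>m$. This contradicts \eqref{eq:twins}.
\end{proof}

In $V[G]$, let $j(g)$ be the point of $\nabla(2^\w)^\w$ represented by $x_g$.

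\begin{lemma}\label{lem:embed}
The map $j$ is injective. If $Z\in V$ is closed in $Y$, then $j[Z]$ is closed in $\nabla(2^\w)^\w$.
\end{lemma}
\begin{proof}
The canonical name for $x_b$ has support $\{b\}$. So by Lemma~\ref{lem:close}, $x_g=^*x_{g'}$ implies $g\approx_eg'$ for every $e$, and hence $g=g'$.

Let $z$ represent a point outside $j[Z]$, and let $s$ be the support of a name for $z$. Consider $c\in s$. If $g_c\notin Z$, then the $\approx_e$-class of $g_c$ misses $Z$ for all sufficiently large $e$. If $g_c\in Z$, then $z\neq^*x_c$ by \eqref{eq:ties}, so $z\not\sim_fx_c$ for some $f$. By Theorem~\ref{thm:dominate}, $z\not\sim_{h_e}x_c$ for all sufficiently large $e$. Since $s$ is countable, a single $e$ is large enough for every $c\in s$.

Suppose $g\in Z$ and $x_g\sim_{h_e}z$. By Lemma~\ref{lem:close}, $g\approx_eg_c$ for some $c\in s$. The choice of $e$ then gives $g_c\in Z$. But \eqref{eq:ties} gives $x_c\sim_{h_e}x_g\sim_{h_e}z$, again contrary to the choice of $e$. So the $\sim_{h_e}$-class of $z$ determines a neighborhood missing $j[Z]$.
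\end{proof}

\begin{theorem}\label{thm:nonnormal}
In $V[G]$, neither $\square(2^\w)^\w$ nor $\nabla(2^\w)^\w$ is normal.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:embed}, $j[Z_0]$ and $j[Z_1]$ are disjoint closed subsets of $\nabla(2^\w)^\w$. Their preimages in $\square(2^\w)^\w$ are disjoint and closed as well. For both assertions, it is enough to show that any open sets $U_0$ and $U_1$ containing these preimages must meet.

By Lemma~\ref{lem:tube}, for $i<2$ and $g\in Z_i$ there is $f_g$ such that $U_i$ contains the $\sim_{f_g}$-class of $x_g$. Fix in $V$ a family of names $\dot f_g$ for these functions. By Theorem~\ref{thm:dominate}, there is a map $\e:Z_0\cup Z_1\to D$ in $V$ with $f_g\leq^*h_{\e(g)}$ for all $g$. Apply Theorem~\ref{thm:matrices} in $V$ to obtain $g_0$, $g_1$ and $g$. By \eqref{eq:ties}, $x_g\sim_{h_{\e(g_i)}}x_{g_i}$ for $i<2$. Hence $x_g\in U_0\cap U_1$.
\end{proof}

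\section{Finding $\CP$ in the extension}\label{sec:finding}

\begin{theorem}\label{thm:CP}
$\CP$ holds in $V[G]$.
\end{theorem}
\begin{proof}
For $\a<\w_2$, let
$$F_\a=\set{h_d}{d\in\w_1\times\a}\qquad\text{and}\qquad u_\a=h_{(0,\a)}.$$
The union of the $F_\a$ is dominating by Theorem~\ref{thm:dominate}.

Let $\dot y$ be a name for a member of $\w^\w$, with antichains $\mathcal A_n$ and support $s$. For all sufficiently large $\a$, the set $L=\w_1\times\a$ captures $\dot y$. Fix such an $\a$, fix $d\in L$, and suppose $p\forces\dot y\not\leq^*\dot h_d$. Let $n_0\geq|h^p_{(0,\a)}|$. It suffices to find $n\geq n_0$ and an extension of $p$ forcing
$$\dot h_d(n)<\dot y(n)\leq\dot h_{(0,\a)}(n).$$

Let $\W$ be the set of conditions that live on $L$, have support contained in $s$, and force $\dot h_d(n)<\dot y(n)=m$ for some particular $n\geq n_0$ and $m$. We check that $\W$ is predense below $p$. Any extension of $p$ has a further extension $p_1$ for which there are $n\geq n_0$ and $v\in\mathcal A_n$ such that $p_1\leq v$, $n<|h^{p_1}_d|$, and $v$ forces $\dot y(n)$ to take a value $m>h^{p_1}_d(n)$. Obtain $w$ from $p_1$ by keeping only the values of $x^{p_1}$ at indices in $s$, the stems at levels in $L$, and the items that occur in $v$. Then $p_1\leq w$, and $w\leq v$ by Lemma~\ref{lem:local}. So $w\in\W$.

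By Lemma~\ref{lem:freeze}(2), there is $q\leq_Lp$ forcing $\dot h_d(n)<\dot y(n)=m$ for some $n\geq n_0$ and $m$. Since $(0,\a)\notin L$, the stem of $q$ at $(0,\a)$ has length $\leq n$. By Lemma~\ref{lem:dense}(3), some extension of $q$ forces $\dot h_{(0,\a)}(n)\geq m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The poset $\PP$ is ccc and has size $2^{\aleph_2}$. Part (1) follows from Theorems~\ref{thm:CP}, \ref{thm:Delta} and~\ref{thm:countable}. Part (2) is Theorem~\ref{thm:nonnormal}.
\end{proof}

\begin{corollary}
The following hold in $V[G]$.
\begin{enumerate}
\item Let $K$ be an analytic subset of a Polish space. Then $\square K^\w$ is paracompact if $K$ is countable, and is not normal otherwise. In particular, $\square(\w+1)^\w$ and $\square\Q^\w$ are paracompact, while $\square[0,1]^\w$ and $\square\R^\w$ are not normal.
\item Let $K_n$, $n\in\w$, be nonempty compact metrizable spaces. Then $\square_nK_n$ is paracompact if all but finitely many $K_n$ are countable, and is not normal otherwise.
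\end{enumerate}
\end{corollary}
\begin{proof}
An uncountable analytic set contains a copy of the Cantor set, which is closed in it by compactness. So if infinitely many factors are uncountable, the product contains a closed copy of $\square(2^\w)^\w$. The positive statements follow from Theorem~\ref{thm:main}(1), together with the fact that the product of a compact space and a paracompact space is paracompact.
\end{proof}

\begin{corollary}\label{cor:cardinals}
In $V[G]$ there are no pathways, and $\bdd=\aleph_1$, $\dom=\aleph_2$ and $\continuum=(2^{\aleph_2})^V$.
\end{corollary}
\begin{proof}
The first statement follows from Lemma~\ref{lem:pathnormal} and Theorem~\ref{thm:nonnormal}. Theorem~\ref{thm:dominate} gives $\dom\leq\aleph_2$. We have $\bdd<\dom$, since $\bdd=\dom$ would make $\square(2^\w)^\w$ paracompact \cite{vD2}. Finally, $\continuum\geq(2^{\aleph_2})^V$ because $j$ is injective, and the reverse inequality follows by counting names.
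\end{proof}

If $V\models\mathsf{GCH}$, then $\continuum=\aleph_3$ in $V[G]$. This cannot be lowered, because by \cite{vD2} and \cite{Roitman1} the non-normality of $\square(2^\w)^\w$ requires $\bdd<\dom<\continuum$.

The last question of \cite{BBD} asks whether a ccc poset must force $\Delta$ if it forces $\dom<\aleph_\w$ over a model of $\mathsf{CH}$. The approach outlined there would produce pathways in all such extensions, and Corollary~\ref{cor:cardinals} shows that this is impossible. In our model $\Delta$ holds although neither pathways nor a scale exist, and this suggests asking whether $\CP$ captures it exactly.

\begin{question}
Does $\Delta$ imply $\CP$?
\end{question}

We have shown that $\Delta$ does not imply the normality of $\square\R^\w$. Our methods say nothing about the opposite direction.

\begin{question}
Does the paracompactness of $\square\R^\w$ imply $\Delta$?
\end{question}

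\end{document}
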